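# LATE POINTS AND THE PROBABILITY OF EARLY COVERING

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal T$ be the cover time of a reversible Markov chain on $n$ states, and $h$ its largest mean hitting time. We show that $\mathbb E e^{-s\mathcal T}$ has the same exponent as the probability that the Gaussian free field of mass $s$ is positive everywhere. Both equal $\exp\{-(1+o(1))\delta/2\}$ whenever $\delta\gg 1+sh$, where $\delta$ is the mean energy of the least excessive majorant of the field. This describes the lower large deviations of the cover time of an arbitrary graph at times $t\gg h$. On a vertex-transitive graph they are governed by the late points: $-\log\mathbf P(\mathcal T\le t)$ is of order $t/\ell(t)$, up to a factor $1\pm\varepsilon$ in time, where $\ell(t)$ is the median time an independent walk needs to find a point left unvisited at time $t$. We also prove that a graph is covered in $un$ steps with probability at most $n^2\exp\{u+3-cnu^{-3}e^{-u}\}$, which gives the optimal exponential rate in a conjecture of Benjamini. Finally, we determine within a factor $4$ the persistence exponent of every centered Gaussian vector with nonnegative correlations.

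**1. Introduction.** Shortly before a random walk covers a finite graph, only a thin set of late points remains unvisited. To finish ahead of schedule, the walk has to be lucky enough to find all of them. This paper determines how much luck is needed.

On the torus $\mathbb Z_N^2$ the cover time is asymptotic to $t_*=\frac4\pi(N\log N)^2$ [12], and its limit law has recently been found [28] (see [14] for Brownian motion). Following Brummelhuis and Hilhorst [9], Dembo, Peres, Rosen and Zeitouni [13] showed that about $N^{2(1-\alpha)}$ points are unvisited at time $\alpha t_*$. These points are strongly clustered: a given disc of radius $N^\beta$ typically contains none of them if $\beta<\sqrt\alpha$, and many if $\beta>\sqrt\alpha$. Independent late points would suggest a probability $\exp(-N^{2(1-\alpha)+o(1)})$ of covering by time $\alpha t_*$. Comets, Gallesco, Popov and Vachkovskaia [10] proved that the correct value is

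$$\exp\big(-N^{2(1-\sqrt\alpha)+o(1)}\big).\tag{1.1}$$

For tori of higher dimension see [20, 22].

On general graphs, the *typical* cover time is determined by the maximum of the Gaussian free field, by the work of Ding, Lee and Peres [16], Ding [15] and Zhai [27]. The accompanying tail bounds are at best polynomial in the number of vertices, so they do not reach probabilities such as (1.1).

To state our results, let $P$ be an irreducible transition matrix on a set $V$ of $n\ge2$ points, reversible with respect to a probability measure $\pi$. Let $X$ be the chain that moves according to $P$ at rate one. Write $\mathcal T(x)$ for the hitting time of $x$, and put

$$\mathcal T_A=\max_{x\in A}\mathcal T(x),\qquad \mathcal T=\mathcal T_V,\qquad h=\max_{x,y}\mathbb E^x\mathcal T(y).$$

The late points at time $t$ form the set $\mathcal L(t)=\{x:\mathcal T(x)>t\}$. Let $\mathcal T'$ be the time at which an independent stationary copy of $X$ hits $\mathcal L(t)$, and set

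$$\ell(t)=\inf\{r:\mathbf P(\mathcal T'\le r)\ge1/2\}\in[0,\infty].$$

THEOREM 1.1. *For each $\varepsilon\in(0,1)$ there is $C_\varepsilon<\infty$ such that, for simple random walk on any vertex-transitive graph and all $t\ge C_\varepsilon h$,*

$$\frac\varepsilon6\,\frac{t}{\ell((1+\varepsilon)t)}-C_\varepsilon\;\le\;-\log\mathbf P(\mathcal T\le t)\;\le\;\frac{t}{\ell((1-\varepsilon)t)}+C_\varepsilon.\tag{1.2}$$

Thus the large deviations can be read off from the geometry of the typical late set. On $\mathbb Z_N^2$, (1.1) is equivalent to $\ell(\alpha t_*)=N^{2\sqrt\alpha+o(1)}$, which is the time needed to cross a disc of the critical radius found in [13].

Theorem 1.1 comes from a result that requires no symmetry. For $s>0$ define a Hilbert norm on functions on $V$ by

$$\|w\|^2=\frac12\sum_{x,y}\pi(x)P(x,y)(w(x)-w(y))^2+s\sum_x\pi(x)w(x)^2 .$$

Let $\eta$ be the free field of mass $s$, that is, the Gaussian vector with density proportional to $e^{-\|w\|^2/2}$. For $A\subseteq V$ let

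$$\delta_A=\delta_A(s)=\mathbb E\min\{\|g\|^2:\ g\ge\eta\text{ on }A\},\qquad m=1+sh.\tag{1.3}$$

Our main result is the following.

THEOREM 1.2. *There is a universal constant $C$ such that for every reversible chain, every $o\in V$, every nonempty $A\subseteq V$ and every $s>0$,*

$$\Big|-\log\mathbb E^oe^{-s\mathcal T_A}-\tfrac12\delta_A\Big|\le C\big(\delta_A^{3/4}m^{1/4}+m\big).\tag{1.4}$$

*The same estimate holds with $\mathbf P(\eta\ge0\text{ on }A)$ in place of $\mathbb E^oe^{-s\mathcal T_A}$.*

So covering a graph early and repelling the massive free field from a hard wall have the same cost, with the same leading constant. That cost is the mean value of a convex quadratic program, and its definition involves no rare event. Hard-wall probabilities on boxes of $\mathbb Z^d$ were computed for the massless field in [4, 5].

COROLLARY 1.3. *For each $\varepsilon\in(0,1)$ there is $C_\varepsilon<\infty$ such that, if $t\ge C_\varepsilon(h+1/s)$, then*

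$$\begin{aligned}\delta_A(s)\ge2(1+\varepsilon)st\quad&\Longrightarrow\quad\mathbf P^o(\mathcal T_A\le t)\le e^{-\varepsilon st/2},\\ \delta_A(s)\le2(1-\varepsilon)st\quad&\Longrightarrow\quad\mathbf P^o(\mathcal T_A\le t)\ge e^{-st}.\end{aligned}$$

The condition $t\gg h$ holds at every fixed fraction of the mean cover time when $h=o(\mathbb E\mathcal T)$, which is the usual condition for concentration of $\mathcal T$.

Our upper bound on probabilities is useful for $t\le h$ as well. Benjamini conjectured that, for fixed $u$, a simple graph is covered in $un$ steps only with exponentially small probability. This was proved for bounded degrees in [3] and in general by Dubroff and Kahn [17]. As far as we know, the dependence of the rate on $u$ had not been determined.

THEOREM 1.4. *There is a universal $c>0$ such that for every reversible chain, every $o\in V$ and every $u\ge1$,*

$$\mathbf P^o(\mathcal T\le un)\le\frac1{\pi(o)}\exp\big\{u+3-c\,n\,u^{-3}e^{-u}\big\}.\tag{1.5}$$

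*The same holds in discrete time.*

On a simple graph $\pi(o)\ge n^{-2}$. For $P\equiv1/n$ the left side of (1.5) equals $(1-e^{-u})^{n-1}$, so the factor $e^{-u}$ is optimal. The theorem contains both Benjamini's conjecture and Feige's lower bound $(1-o(1))n\log n$ for the mean cover time [19].

The quantity (1.3) also controls hard-wall probabilities without any Markov structure.

THEOREM 1.5. *Let $(Y_i)_{i\le n}$ be a centered Gaussian vector with nonnegative covariances. With the convention $0/0=0$, set*

$$\delta=\mathbb E\sup_{\nu\in[0,\infty)^n}\frac{(\sum_i\nu_iY_i)_+^2}{\operatorname{Var}(\sum_i\nu_iY_i)}.$$

*Then*

$$\delta/2\le-\log\mathbf P(Y_i\ge0\text{ for all }i)\le2\delta.\tag{1.6}$$

For the field $\eta$ on $A$ this $\delta$ equals $\delta_A$. It is the statistical dimension of a cone in the sense of [2], and the first inequality in (1.6) is standard. The second appears to be new. Earlier estimates such as [11, 21] assume stationarity or regularity of the covariance.

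The proofs follow this picture. The cheapest way to produce local times $F(x)^2$ is to tilt the walk by $F$, as in Donsker–Varadhan theory. The relative entropy of the tilt, plus $s$ times the time spent, is $\|F\|^2$. By the isomorphism theorem, a point is then late roughly when $\eta>\sqrt2F$ there. This suggests taking for $\sqrt2F$ the mean of the optimal majorant in (1.3), at cost at most $\delta_A/2$.

The tilted walk still leaves late points, possibly very many. We show that their own value of $\delta$ is a small fraction of $\delta_A$. It remains to cover an arbitrary set $U$ at cost $O(\delta_U+m)$. We do this first with many independent paths, and then glue these into one path at bounded cost per path.

*Organization.* Section 2 collects facts about the free field and tilted walks. Section 3 gives the upper bounds on probabilities and proves Theorem 1.4. Sections 4–6 develop the lower bound, and Section 7 completes the proofs of Theorem 1.2 and Corollary 1.3. Theorems 1.1 and 1.5 are proved in Sections 8 and 9. Section 10 lists open problems.

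**2. Preliminaries.**

CONVENTION. The letters $c,C$ denote positive universal constants, which may change from line to line. Measures are nonnegative, and $\nu(w)=\sum_x\nu(x)w(x)$. We write

$$D=h+1/s,\qquad\Lambda_o(A)=-\log\mathbb E^oe^{-s\mathcal T_A},$$

so that $m=sD$. We write $\Lambda_\pi(A)$ for the stationary start.

We regard $V$ as a network with conductances $c_{xy}=\pi(x)P(x,y)$. Its effective resistances $R(x,y)$ are the commute times, so $R\le2h$. Let $L_t^x=\pi(x)^{-1}\int_0^t\mathbf 1\{X_r=x\}\,dr$. The covariance of $\eta$ is

$$G(x,y)=\mathbb E^x\int_0^\infty e^{-st}\,dL_t^y,$$

and $\langle G\nu,w\rangle=\nu(w)$. The spectral expansions of $G(x,x)$ and $\mathbb E^\pi\mathcal T(x)$ (see [1], Chapter 3) give

$$G(x,x)\le1/s+\mathbb E^\pi\mathcal T(x)\le D.\tag{2.1}$$

Also $\|1\|^2=s$, and $|w|$ and $w_+$ have norm at most $\|w\|$.

Let $\Pi_A$ be the projection onto the cone $\{G\nu:\operatorname{supp}\nu\subseteq A\}$. The polar cone is $\{w\le0\text{ on }A\}$. Thus $\Pi_Aw=G\nu$ is the function of least norm that dominates $w$ on $A$, it equals $w$ on $\operatorname{supp}\nu$, and $\|G\nu\|^2=\nu(w)$. In particular $\delta_A=\mathbb E\|\Pi_A\eta\|^2$.

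The norm $\|\Pi_Aw\|$ is convex in $w$, and nondecreasing in both $w$ and $A$. The map $\Pi_A$ is $1$-Lipschitz and piecewise linear, and its Jacobian is almost everywhere an orthogonal projection.

The function $\Pi_A1$ is the probability of hitting $A$ before an independent exponential time of rate $s$. Put

$$\operatorname{cap}(A)=\|\Pi_A1\|^2=s\,\pi(\Pi_A1),\qquad\Theta(A)=\mathbb E\|\Pi_A(\eta+\sqrt D)\|^2.$$

Cauchy–Schwarz, monotonicity and Jensen's inequality give, for every measure $\nu$,

$$\nu(A)\le\|G\nu\|\sqrt{\operatorname{cap}(A)},\qquad\max\{\delta_A,\,D\operatorname{cap}(A)\}\le\Theta(A)\le2\delta_A+2m.\tag{2.2}$$

We use two theorems about an arbitrary finite connected network with a root. Let $\chi$ be its free field, vanishing at the root. Start the walk at the root, stop it when its local time there reaches $u$, and let $L$ be its local times, independent of $\chi$. The generalized second Ray–Knight theorem [18] states that

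$$L+\tfrac12\chi^2\overset{\rm law}=\tfrac12(\chi+\sqrt{2u})^2.\tag{2.3}$$

Lupu [24] and Zhai ([27], Theorem 3.1) proved the stochastic domination of fields

$$\sqrt{2L}\preceq(\chi+\sqrt{2u})_+.\tag{2.4}$$

We say that a random field $L\ge0$ has *profile $F$ and defect $\gamma$* if there is a centered Gaussian field $\psi$, independent of $L$, such that

$$L+\tfrac12\psi^2\overset{\rm law}=\tfrac12(\psi+\sqrt2F)^2$$

and $\psi$ can be coupled with $\eta$ so that $\mathbb E\|\psi-\eta\|^2\le\gamma^2$. In that case $\mathbb EL=F^2$.

A *free path* is the stationary chain run for an independent exponential time of rate $s$. Let $\mathbf M$ be its law. Poisson clouds of such paths are the finitary interlacements of [8]. The tilt in (ii) below is modeled on [23].

LEMMA 2.1. *Let $a>0$, let $\rho$ be a measure, and put $F=a+G\rho$.*

(i) *For each $o$ there are a law $\mathbf Q$ for the walk started at $o$, and a stopping time $T$ with $X_T=o$, such that*

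$$\mathbb E_{\mathbf Q}\Big[\log\frac{d\mathbf Q}{d\mathbf P^o}\Big|_{\mathcal F_T}+sT\Big]=\|F\|^2.$$

*Under $\mathbf Q$, the field $L_T$ has profile $F$ and defect $(1+2h\|F\|^2/a^2)^{1/2}$.*

(ii) *Let $r=\exp\{\sum_x\rho(x)L^x/F(x)\}$, where $L$ denotes the local times of a path. The measure $a^2s\,r\,\mathbf M$ has total mass $a^2s+a\rho(V)$. The total local time of a Poisson process of paths with this intensity has profile $F$ and defect $(D\rho(F))^{1/2}/a$.*

PROOF. We have $F=G\sigma$ with $\sigma=as\pi+\rho$, that is, $(1+s-P)F=\sigma/\pi$. Expanding $\langle F,w^2/F\rangle=\sigma(w^2/F)$ gives

$$\frac12\sum_{x,y}c_{xy}F(x)F(y)\Big(\frac{w(x)}{F(x)}-\frac{w(y)}{F(y)}\Big)^2=\|w\|^2-\sigma(w^2/F).\tag{2.5}$$

Suppose $\psi$ has density proportional to $e^{-Q/2}$ on a subspace $W$, where $Q\le\|\cdot\|^2$ is a positive definite quadratic form. Then $\psi$ can be realized as the orthogonal projection of $\eta$ on $W$ plus an independent Gaussian vector in $W$. Since $\mathbb EQ(\psi)=\dim W$, this coupling satisfies

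$$\mathbb E\|\psi-\eta\|^2=\operatorname{codim}W+\mathbb E\big[\|\psi\|^2-Q(\psi)\big].\tag{2.6}$$

(i) Let $\mathbf Q$ have jump rates $P(x,y)F(y)/F(x)$. Its reversible measure is $\pi F^2$ and its conductances are $c_{xy}F(x)F(y)$. Let $T$ be the time at which $L^o$ reaches $F(o)^2$.

Apply (2.3) to this network, with root $o$ and $u=1$, and multiply by $F^2$. This gives the profile $F$, with $\psi=F\chi$. The form $Q$ is (2.5), restricted to $\{w(o)=0\}$. As $F\ge a$, Rayleigh's monotonicity principle gives $\operatorname{Var}\chi_x\le2h/a^2$. Hence (2.6) is at most $1+2h\sigma(F)/a^2$, and $\sigma(F)=\|F\|^2$.

Finally, since $X_T=X_0$,

$$\log\frac{d\mathbf Q}{d\mathbf P^o}\Big|_{\mathcal F_T}+sT=\int_0^T\frac{(1+s-P)F}{F}(X_t)\,dt=\sigma(L_T/F),$$

and the right side has mean $\sigma(F)$.

(ii) Add to the tilted network a root $\dagger$, joined to each $x$ by the conductance $as\pi(x)F(x)$. The excursions from $\dagger$ up to local time $1$ form a Poisson process. They start at $x$ with intensity $as\pi(x)F(x)$, so their mean number is $a^2s+a\rho(V)$. They jump at the tilted rates and are killed at rate $as/F(x)$.

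The total rate of jumping or killing at $x$ is therefore $1+s-\rho(x)/(\pi(x)F(x))$. In the density with respect to $a^2s\mathbf M$, the ratios of values of $F$ telescope, and the holding times contribute $r$.

Again (2.3) gives the profile, now with $Q(w)=\|w\|^2-\rho(w^2/F)$ on the whole space. By Rayleigh's principle $\operatorname{Var}\chi_x\le G(x,x)/a^2\le D/a^2$, and (2.6) gives the defect. □

**3. Upper bounds for probabilities.** Let $\Lambda_*(A)=-\log\mathbf P(\eta\ge0\text{ on }A)$. We use Talagrand's inequality [26]: the squared Wasserstein distance between a law and the standard Gaussian law is at most twice their relative entropy. In particular, for a standard Gaussian vector $Z$ and a closed set $K$,

$$\mathbb E\operatorname{dist}(Z,K)^2\le-2\log\mathbf P(Z\in K).\tag{3.1}$$

PROPOSITION 3.1. *We have $\Lambda_\pi(A)\le\Lambda_o(A)+sh$ and*

$$\sqrt{\delta_A/2}\le\sqrt{\Lambda_*(A)}\le\sqrt{\Lambda_\pi(A)+1}+1.\tag{3.2}$$

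PROOF. For the first claim, wait until the walk hits $o$ and use $\mathbb E^\pi e^{-s\mathcal T(o)}\ge e^{-sh}$. The first inequality in (3.2) is (3.1).

Join a root to each $x$ by the conductance $s\pi(x)$. The free field of this network is $\eta$. The excursions up to local time $1/s$ are a Poisson number, of mean one, of independent free paths. A free path covers $A$ with probability $e^{-\Lambda_\pi(A)}$. With $b=\sqrt{2/s}$, (2.4) therefore gives

$$(1-e^{-1})e^{-\Lambda_\pi(A)}\le\mathbf P(\eta+b\ge0\text{ on }A)=:e^{-\Lambda'}.$$

So $\Lambda'\le\Lambda_\pi(A)+1$.

The law of $\eta$ conditioned on this last event has relative entropy $\Lambda'$, so its mean has norm at most $\sqrt{2\Lambda'}$. Translate this law by the constant $b$, which has norm $\sqrt2$. The result is carried by $\{w\ge0\text{ on }A\}$ and has relative entropy at most $\Lambda'+2\sqrt{\Lambda'}+1$. Hence $\Lambda_*(A)\le(\sqrt{\Lambda'}+1)^2$. □

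PROOF OF THEOREM 1.4. Let $s=e^{-v}$. We first show that, for $v$ larger than a universal constant,

$$\delta_V(s)/2\ge ns(v-3\log v).\tag{3.3}$$

Put $S=\sum_x\pi(x)G(x,x)$. Since $\Pi_V\eta\ge\eta_+$, we have $\delta_V\ge sS/2$. This proves (3.3) if $S\ge4nv$, so assume $S<4nv$.

The variables $\xi_x=\langle\eta,\mathbf 1_x\rangle/\|\mathbf 1_x\|$ are standard normal and have nonpositive correlations. Moreover $\mathbb E[\eta_x\mid\xi_x]=\xi_x/\|\mathbf 1_x\|$ and $\|\mathbf 1_x\|^2\le(1+s)\pi(x)$. Let $p=4sv^2$, and define $b$ by $\mathbf P(\xi_x\ge b)=p$. Then $b^2/2=v-\frac52\log v+O(1)$. Consider the random measure

$$\nu(x)=p^{-1}\sqrt{\pi(x)}\,\mathbf 1\{\xi_x\ge b\}.$$

It satisfies $\mathbb E\nu(\eta)\ge nb/\sqrt{1+s}$.

By Slepian's inequality, $\mathbf P(\xi_x\ge b,\xi_y\ge b)\le p^2$ for $x\ne y$. The nonnegative matrix $\sqrt{\pi(x)}\,G(x,y)\sqrt{\pi(y)}$ has operator norm $1/s$. Hence

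$$\mathbb E\|G\nu\|^2\le\frac ns+\frac Sp\le\frac ns\Big(1+\frac1v\Big).$$

Since $\nu(\eta)\le\|G\nu\|\,\|\Pi_V\eta\|$, Cauchy–Schwarz gives

$$\delta_V\ge\frac{nsb^2}{(1+s)(1+1/v)},$$

and (3.3) follows.

Now take $v=u+3\log u+C_1$, with $C_1$ so large that $v-3\log v\ge u+2$ for all $u\ge1$. Put $y=ns(u+2)$. By (3.2) and (3.3),

$$\Lambda_\pi(V)\ge y-2\sqrt y-1\ge y-ns-u-3.$$

Therefore

$$\mathbf P^\pi(\mathcal T\le un)\le e^{sun-\Lambda_\pi(V)}\le e^{u+3-ns},$$

which implies (1.5). If $\mathcal T^{\rm d}$ is the number of steps needed to cover, then $\mathbb Ee^{-s\mathcal T}=\mathbb E(1+s)^{-\mathcal T^{\rm d}}\ge\mathbb Ee^{-s\mathcal T^{\rm d}}$. So the same bound holds in discrete time. □

**4. Late points of a tilted walk.** In this section we fix $U\subseteq V$ and write $g=\Pi_U\eta$ and $f=\mathbb Eg$. Then $f=G\rho$ for a measure $\rho$ on $U$, and $\|f\|^2\le\delta_U$.

Each value $g(x)$ is concentrated on the scale $\sqrt D$. The next lemma says that the points where this concentration fails carry little energy.

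LEMMA 4.1. *For every $z\ge1$,*

$$\mathbb E\big\|(|g-f|-z\sqrt D)_+\big\|^2\le20\,\delta_U/z^2.$$

PROOF. Put $w=g-f$, and let $\nabla$ be the gradient with respect to the coordinates of $\eta$ in an orthonormal basis. Write $\|w\|^2=\sum_\alpha Y_\alpha^2$, where the $Y_\alpha$ are the edge terms $\sqrt{c_{xy}}(w(x)-w(y))$ and the vertex terms $\sqrt{s\pi(x)}\,w(x)$. Then $\sum_\alpha\mathbb EY_\alpha^2\le\delta_U$. If $J$ is the Jacobian of $\Pi_U$, Gaussian integration by parts gives

$$\sum_\alpha\mathbb E|\nabla Y_\alpha|^2=\mathbb E\operatorname{tr}J^2=\mathbb E\operatorname{tr}J=\mathbb E\langle\eta,g\rangle=\delta_U.$$

By (2.1), $w(x)$ is a centered $\sqrt D$-Lipschitz function of $\eta$, so $\mathbb Ee^{w(x)^2/(4D)}\le\sqrt2$. The duality formula for entropy and the Gaussian logarithmic Sobolev inequality (see [7]) yield

$$\mathbb E\Big[Y_\alpha^2\,\frac{w(x)^2}D\Big]\le4\operatorname{Ent}(Y_\alpha^2)+2\,\mathbb EY_\alpha^2\le8\,\mathbb E|\nabla Y_\alpha|^2+2\,\mathbb EY_\alpha^2.\tag{4.1}$$

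The term indexed by $\alpha$ in $\|(|w|-z\sqrt D)_+\|^2$ is at most $Y_\alpha^2$. It vanishes unless $|w(x)|\ge z\sqrt D$ at one of the at most two vertices $x$ of $\alpha$. So it is at most $Y_\alpha^2\sum_{x\in\alpha}w(x)^2/(z^2D)$. Sum over $\alpha$ and use (4.1). □

The following estimate is used three times below. Its starting point, that the isomorphism compares a late point with an independent copy of the field, comes from [15, 16].

LEMMA 4.2. *Let $0<\lambda\le1$, $z\ge1$ and $b\ge0$. Suppose that $L$ has profile $F$ and defect $\gamma$, and that on $U$*

$$\sqrt2F\ge\sqrt{1+\lambda^2}\,(f+z\sqrt D)+\sqrt D+\lambda b.\tag{4.2}$$

*Let $U'=\{x\in U:L^x=0\}$. Then, for $\eta$ independent of $L$,*

$$\mathbb E\|\Pi_{U'}(\eta+b)\|^2\le\lambda^{-2}\big(7\sqrt{\delta_U}/z+2\gamma\big)^2.\tag{4.3}$$

PROOF. Realize the identity in law as an equality

$$L+\tfrac12\psi''^2=\tfrac12(\sqrt2F-\psi')^2,$$

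where $\psi'$ and $\psi''$ both have the law of $\psi$. Write $\psi'=\eta'+\zeta'$ and $\psi''=\eta''+\zeta''$, where $\eta',\eta''$ have the law of $\eta$, and $\mathbb E\|\zeta'\|^2,\mathbb E\|\zeta''\|^2\le\gamma^2$. We may arrange that $(\psi'',\eta'')$ is independent of $L$, and that $\eta$ is independent of all these fields. On $U'$,

$$\sqrt2F\le\psi'+|\psi''|\le\eta'+|\eta''|+|\zeta'|+|\zeta''|.\tag{4.4}$$

Write $\Pi_{U'}(\eta+b)=G\nu$, and let $E=\mathbb E\|G\nu\|^2=\mathbb E\nu(\eta+b)$ be the left side of (4.3). The measure $\nu$ is carried by $U'$ and is independent of $\eta''$. Hence $\mathbb E\nu(|\eta''|)\le\sqrt D\,\mathbb E\nu(V)$. Also $\mathbb E\nu(|\zeta'|+|\zeta''|)\le2\gamma\sqrt E$ by Cauchy–Schwarz.

Integrate (4.4) against $\nu$, take expectations, add $\lambda E$ to both sides and use (4.2). This gives

$$\lambda E\le\sqrt{1+\lambda^2}\;\mathbb E\nu(\tilde\eta-f-z\sqrt D)+2\gamma\sqrt E,\qquad\tilde\eta=\frac{\lambda\eta+\eta'}{\sqrt{1+\lambda^2}}.$$

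The field $\tilde\eta$ has the law of $\eta$, and $\tilde\eta\le\Pi_U\tilde\eta$ on $U$. By Lemma 4.1,

$$\mathbb E\nu(\tilde\eta-f-z\sqrt D)\le\mathbb E\Big[\|G\nu\|\,\big\|(\Pi_U\tilde\eta-f-z\sqrt D)_+\big\|\Big]\le\sqrt E\,\sqrt{20\delta_U}/z.$$

As $\sqrt{40}<7$, we obtain (4.3). □

**5. Covering by independent paths.**

LEMMA 5.1. *For every $U\subseteq V$ there is an integer $1\le N\le C(\Theta(U)+m)$ such that $N$ independent free paths cover $U$ with probability at least $\frac12e^{-C\Theta(U)}$.*

PROOF. Let $z=100$, $a=3z\sqrt D$ and $\mathbf m=a^2s\mathbf M$. We first describe one round of covering.

Given $W\subseteq V$, write $\mathbb E\Pi_W\eta=G\rho$ and $F=a+G\rho$. Consider the Poisson process of intensity $r\mathbf m$ from Lemma 2.1(ii). By (2.2),

$$a\rho(V)\le3z\,\Theta(W),\qquad\rho(F)=\|G\rho\|^2+a\rho(V)\le4z\,\Theta(W).\tag{5.1}$$

So its defect satisfies $\gamma^2\le\Theta(W)/z$. Condition (4.2) holds on $W$ with $\lambda=1$ and $b=\sqrt D$. Hence the set $W'$ of points of $W$ missed by the process satisfies

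$$\mathbb E\Theta(W')\le(7/z+2/\sqrt z)^2\,\Theta(W)\le\tfrac12\Theta(W).\tag{5.2}$$

Let $H$ be the set of paths that hit $W$. Then $r\ge1$ everywhere, $r=1$ off $H$, and $\mathbf m(H)=a^2\operatorname{cap}(W)$. The mean local time under $r\mathbf m$ is $F^2$. So (2.2) and (5.1) give

$$\int r\log r\,d\mathbf m=\rho(F)\le C\Theta(W),\qquad\int_Hr\,d\mathbf m=a\rho(V)+a^2\operatorname{cap}(W)\le C\Theta(W).\tag{5.3}$$

A Poisson process of intensity $\mathbf m$ is the union of independent processes of intensities $2^{-j}\mathbf m$, $j\ge1$. We change their joint law as follows. Let $U_{j-1}$ be the part of $U$ missed by the first $j-1$ processes. Given those processes, take $W=U_{j-1}$, and give the $j$th process the intensity $r\mathbf m$ on $H$ and $2^{-j}\mathbf m$ off $H$.

Under the new law, (5.2) gives $\mathbb E\Theta(U_j)\le2^{-j}\Theta(U)$. Since $\Theta$ is positive on nonempty sets, $U$ is almost surely covered. The conditional relative entropy of the $j$th step is

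$$\int_H\big(r\log(2^jr)-r+2^{-j}\big)\,d\mathbf m\le Cj\,\Theta(U_{j-1}),$$

by (5.3). The total relative entropy is therefore at most $C\Theta(U)$. Consequently, the original process covers $U$ with probability at least $e^{-C\Theta(U)}$.

The number of its paths is Poisson with mean $9z^2m$, and exceeds $N$ with probability at most $e^{18z^2m-N}$. Choose $N$ to be the least integer for which this is at most $\frac12e^{-C\Theta(U)}$. □

**6. Gluing paths together.** Joining $N$ paths in a prescribed order can cost a large factor for each path. The next lemma avoids this loss by leaving the order free.

LEMMA 6.1. *If $N\ge1$ independent free paths cover $U$ with probability $p$, then for every $o$,*

$$\mathbb E^oe^{-s\mathcal T_U}\ge p^4e^{-C(N+sh)}.$$

The connections will be organized along spanning trees. Fix points $z_0,\dots,z_k\in V$, not necessarily distinct, and call $0,\dots,k$ their *labels*. Put $\kappa=1/h$ and $L^{\mathbf z}=\sum_iL^{z_i}$. For $s\ge0$ let

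$$P_s(i,j)=\kappa\,\mathbb E^{z_i}\int_0^\infty e^{-st-\kappa L_t^{\mathbf z}}\,dL_t^{z_j}.\tag{6.1}$$

This matrix is symmetric. For a spanning tree $\mathsf T$ of the complete graph on the labels, write $P_s(\mathsf T)$ for the product of $P_s$ over its edges.

LEMMA 6.2. *For every choice of $z_0,\dots,z_k$, we have $\sum_{\mathsf T}P_s(\mathsf T)\ge4^{-k}e^{-2sh}$.*

PROOF. Let label $j$ ring at rate $\kappa$ per unit of local time at $z_j$. Then $P_0(i,j)$ is the probability that the first ring has label $j$, for the walk started at $z_i$. So $P_0$ is stochastic. It equals $\kappa G^\kappa(z_i,z_j)$, where $G^\kappa$ is the Green function of the walk killed at the first ring.

Let $v\in\mathbb R^{k+1}$ have sum zero. Let $\phi$ be a voltage on $V$ produced by feeding in the current $v_i$ at $z_i$, for each $i$, and put $w_i=v_i+\kappa\phi(z_i)$. Then $\phi=\sum_jG^\kappa(\cdot,z_j)w_j$, so $(I-P_0)w=v$. Taking $v=\mathbf 1_i-\mathbf 1_j$ shows that the network on the labels with conductances $P_0$ has effective resistances

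$$R_0(i,j)=v\cdot w=2+\kappa R(z_i,z_j)\le4.$$

By the matrix-tree theorem, $\sum_{\mathsf T}P_0(\mathsf T)$ is the reciprocal of the determinant of a positive definite matrix with diagonal $R_0(0,i)$, $1\le i\le k$. Hadamard's inequality gives $\sum_{\mathsf T}P_0(\mathsf T)\ge4^{-k}$.

Let $d(i,j)$ be the mean time of the first ring from $z_i$, given that its label is $j$. Then $P_s(i,j)\ge P_0(i,j)e^{-sd(i,j)}$. Since $\kappa\sum_jG^\kappa(x,z_j)=1$ for all $x$,

$$\sum_{i,j}P_0(i,j)d(i,j)=\sum_{i,j}\sum_x\pi(x)G^\kappa(z_i,x)\,\kappa G^\kappa(x,z_j)=h.$$

A random tree with law proportional to $P_0(\mathsf T)$ contains the edge $ij$ with probability $P_0(i,j)R_0(i,j)$, by Kirchhoff's formula (see [25], Chapter 4). The mean of the sum of $d$ over its edges is thus at most $2h$. Jensen's inequality completes the proof. □

PROOF OF LEMMA 6.1. Define measures on finite paths from $x$ to $y$ by

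$$\mathbf W_{x,y}(\Phi)=s\,\mathbb E^x\int_0^\infty e^{-st}\,\Phi(X|_{[0,t]})\,dL_t^y.$$

Then $\mathbf M=\sum_{x,y}\pi(x)\pi(y)\mathbf W_{x,y}$, and time reversal maps $\mathbf W_{x,y}$ to $\mathbf W_{y,x}$.

Let $k=2N$ and $z_0=o$, and fix $\mathbf z=(z_1,\dots,z_{2N})$. For a permutation $\alpha$ of $\{1,\dots,N\}$, let $p_\alpha(\mathbf z)$ be the mass that $\bigotimes_i\mathbf W_{z_i,z_{N+\alpha(i)}}$ gives to the families of paths that cover $U$. Let $\bar p(\mathbf z)$ be the average of $p_\alpha(\mathbf z)$ over $\alpha$. The mean of $\bar p$ under $\pi^{\otimes2N}$ is $p$.

Take two permutations $\alpha,\alpha'$, and two spanning trees $\mathsf T,\mathsf T'$ on the labels *with the same degree sequence*. Form a directed multigraph with four types of edges:

1. the edges of $\mathsf T$, directed towards $0$;
2. the edges of $\mathsf T'$, directed away from $0$;
3. the edges $i\to N+\alpha(i)$;
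4. the edges $N+\alpha'(i)\to i$.

We call the first two types *links* and the last two *free edges*. The multigraph is connected and has $6N$ edges, and every in-degree equals the corresponding out-degree. Fix an Euler circuit starting at $0$. The circuit, with the types of its steps, determines $(\mathsf T,\mathsf T',\alpha,\alpha')$.

Assign to a free edge $i\to j$ the path measure $\mathbf W_{z_i,z_j}$. Assign to a link $i\to j$ the path measure of mass $P_s(i,j)$ obtained by inserting $\Phi(X|_{[0,t]})$ in (6.1). Concatenate the paths along the circuit. Let $Z(\mathbf z)$ be the mass of the event that the concatenation covers $U$, summed over all quadruples $(\mathsf T,\mathsf T',\alpha,\alpha')$. We estimate the mean $\bar Z$ of $Z$ under $\pi^{\otimes2N}$ in two ways.

*Lower bound.* The contribution of one quadruple is at least $P_s(\mathsf T)P_s(\mathsf T')p_\alpha p_{\alpha'}$, by reversibility. There are at most $4^k$ degree sequences. Cauchy–Schwarz over degree sequences gives

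$$Z(\mathbf z)\ge4^{-k}\Big(\sum_{\mathsf T}P_s(\mathsf T)\Big)^2\big(N!\,\bar p(\mathbf z)\big)^2.$$

By Lemma 6.2 and Jensen's inequality,

$$\bar Z\ge e^{-CN-4sh}(N!)^2p^2.\tag{6.2}$$

*Upper bound.* Consider a circuit with labels $0=i_0,i_1,\dots,i_{6N}$. By the Markov property, its contribution to $Z(\mathbf z)$ is

$$\mathbb E^o\int_{0=t_0<t_1<\dots<t_{6N}}\mathbf 1\{\mathcal T_U\le t_{6N}\}\,e^{-st_{6N}}\prod_{l\text{ free}}s\,dL_{t_l}^{z_{i_l}}\prod_{l\text{ link}}\kappa\,e^{-\kappa(L^{\mathbf z}_{t_l}-L^{\mathbf z}_{t_{l-1}})}\,dL_{t_l}^{z_{i_l}}.$$

Each of the labels $1,\dots,2N$ is the end of exactly one free step. Averaging over $\mathbf z$ therefore replaces each factor $s\,dL^{z_{i_l}}_{t_l}$ of a free step by $s\,dt_l$, and sets $z_{i_l}=X_{t_l}$. Let $u_1<\dots<u_{2N}$ be the end times of the free steps. On the domain of integration,

$$\mathbf 1\{\mathcal T_U\le t_{6N}\}\,e^{-st_{6N}}\le e^{-s\mathcal T_U/2}\,e^{-su_{2N}/2}.$$

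There are at most $4^{6N}$ sequences of types, and $(2N)!$ orders in which the labels can end the free steps. Fix these, the path $X$, and the times $u_1,\dots,u_{2N}$. This also fixes $\mathbf z$. Now sum over the end labels of the links and integrate over their end times, starting with the last link. Each link contributes at most $1$, because for every $t'$

$$\sum_j\int_{t'}^\infty\kappa\,e^{-\kappa(L_t^{\mathbf z}-L_{t'}^{\mathbf z})}\,dL_t^{z_j}\le1.$$

The remaining integral of $s^{2N}e^{-su_{2N}/2}$ over $0<u_1<\dots<u_{2N}$ equals $2^{2N}$. Thus

$$\bar Z\le e^{CN}(2N)!\;\mathbb E^oe^{-s\mathcal T_U/2}.\tag{6.3}$$

Combine (6.2) and (6.3) with $(2N)!\le4^N(N!)^2$ and $\mathbb E^oe^{-s\mathcal T_U}\ge(\mathbb E^oe^{-s\mathcal T_U/2})^2$. □

Lemmas 5.1 and 6.1 give, for all $U$ and $o$,

$$\Lambda_o(U)\le C(\Theta(U)+m).\tag{6.4}$$

**7. The Laplace transform of the cover time.**

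PROOF OF THEOREM 1.2. Write $\delta=\delta_A$. Proposition 3.1 gives $\Lambda_o(A)\ge\delta/2-\sqrt{2\delta}-m$, which is one half of (1.4). If $\delta\le m$, the other half follows from (6.4) and (2.2). So assume $\theta:=m/\delta<1$, and set

$$z=\theta^{-1/4},\qquad\lambda=\theta^{1/8},\qquad a=3z\sqrt D,\qquad F=a+\sqrt{\frac{1+\lambda^2}2}\;\mathbb E\Pi_A\eta.$$

The constant function $a$ has norm $3z\sqrt m=3\theta^{1/4}\sqrt\delta$. Hence

$$\|F\|^2\le\delta/2+C\theta^{1/4}\delta.$$

Run the tilted walk of Lemma 2.1(i) up to time $T$, and let $U'$ be the part of $A$ that it misses. Its defect satisfies

$$\gamma^2\le1+\|F\|^2/z^2\le C\theta^{1/2}\delta,$$

since $1\le m=\theta\delta$. Condition (4.2) holds with $U=A$ and $b=\sqrt D$. Lemma 4.2 gives

$$\mathbb E_{\mathbf Q}\Theta(U')\le C\lambda^{-2}\theta^{1/2}\delta=C\theta^{1/4}\delta.$$

By the strong Markov property at $T$ and a change of measure,

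$$\mathbb E^oe^{-s\mathcal T_A}\ge\mathbb E_{\mathbf Q}\exp\Big\{-\log\frac{d\mathbf Q}{d\mathbf P^o}\Big|_{\mathcal F_T}-sT-\Lambda_o(U')\Big\}.$$

Jensen's inequality, Lemma 2.1(i) and (6.4) now give

$$\Lambda_o(A)\le\|F\|^2+C\big(\mathbb E_{\mathbf Q}\Theta(U')+m\big)\le\delta/2+C\theta^{1/4}\delta.$$

This proves (1.4). Since $\Lambda_\pi(A)\le\max_o\Lambda_o(A)$, the statement about $\Lambda_*(A)$ follows from (1.4) and (3.2). □

PROOF OF COROLLARY 1.3. The right side of (1.4) is at most $\varepsilon\delta_A/10+C'_\varepsilon m$, and the hypothesis on $t$ says that $st\ge C_\varepsilon m$. Take $C_\varepsilon$ large.

In the first case $\Lambda_o(A)\ge(1+\varepsilon/2)st$, and Markov's inequality applies. In the second case $\Lambda_o(A)\le st-1$, and so

$$\mathbf P^o(\mathcal T_A\le t)\ge e^{-\Lambda_o(A)}-e^{-st}\ge e^{-st}.\qquad\square$$

**8. Late points on transitive graphs.** In this section the graph is vertex-transitive, $\delta=\delta_V(s)$, and

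$$q(s,t)=\mathbb Ee^{-s\mathcal T'}=s^{-1}\,\mathbb E\operatorname{cap}(\mathcal L(t))$$

is the probability that an independent free path meets $\mathcal L(t)$. We show that $q$ drops from near $1$ to near $0$ at time $\delta/(2s)$.

LEMMA 8.1. *For each $\varepsilon\in(0,1)$ there is $C_\varepsilon$ such that the following hold whenever $t\ge C_\varepsilon D$.*

(i) *If $\delta\le2(1-\varepsilon)st$, then $q(s,t)<1/10$.*

(ii) *If $\delta\ge2(1+\varepsilon)st$, then $q(s,t)>9/10$.*

PROOF. By transitivity $f=\mathbb E\Pi_V\eta$ is constant, and $f\le f_0:=\sqrt{\delta/s}$.

Let $T_u$ be the time at which the local time at the starting point reaches $u$. Apply Lemma 2.1(i) with $\rho=0$ and $a=\sqrt u$, so that there is no tilt. The field $L_{T_u}$ has profile $\sqrt u$ and defect $\sqrt{2m}$, and $\psi$ is the free field pinned at the starting point.

By (2.3), the local times have mean $u$ and covariances $2u\operatorname{Cov}(\psi_x,\psi_y)\le4uh$. So $T_u=\pi(L_{T_u})$ has mean $u$ and variance at most $4uh$. By Chebyshev's inequality, it suffices to show that $s^{-1}\mathbb E\operatorname{cap}(\mathcal L(T_u))$ tends uniformly, as $D/t\to0$, to $0$ in case (i) with $u=(1-\varepsilon/2)t$, and to $1$ in case (ii) with $u=(1+\varepsilon/2)t$.

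(i) Here $\sqrt{2u}-f\ge\varepsilon\sqrt t/3$. So (4.2) holds with $\lambda=\varepsilon/20$, $b=\sqrt t$ and $z\sqrt D=\varepsilon\sqrt t/20$. By Jensen's inequality and Lemma 4.2,

$$t\,\mathbb E\operatorname{cap}(\mathcal L(T_u))\le\mathbb E\|\Pi_{\mathcal L(T_u)}(\eta+b)\|^2\le C\varepsilon^{-4}sD.$$

(ii) By (2.4) and the symmetry of $\psi$, the set $\mathcal L(T_u)$ stochastically contains $B=\{\psi\ge\sqrt{2u}\}$. Write $\psi=\eta+\zeta$ with $\mathbb E\|\zeta\|^2\le2m$, and $g=\Pi_V\eta=G\nu$. Put

$$\theta=(m/\delta)^{1/4}\le(D/t)^{1/4},\qquad w=(|g-f|-\theta f_0)_+.$$

Lemma 4.1 with $z=1/\theta$ and Cauchy–Schwarz give

$$\mathbb E\nu(w)\le5\theta\delta,\qquad\mathbb E\nu(|\zeta|)\le2\theta\delta.$$

Also $\mathbb E\nu(V)=\mathbb E\langle1,g\rangle=sf$. Hence

$$\delta=\mathbb E\nu(g)\le sf_0(f+\theta f_0)+5\theta\delta,$$

so that $f\ge(1-6\theta)f_0$. On the other hand $\sqrt{2u}\le(1-\varepsilon/8)f_0$.

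On $\operatorname{supp}\nu\setminus B$ we have $g=\eta<\sqrt{2u}+|\zeta|$. For small $\theta$ it follows that on this set

$$w+|\zeta|\ge(\varepsilon/8-7\theta)f_0\ge\varepsilon f_0/16.$$

Therefore $\mathbb E\nu(V\setminus B)\le C\theta sf_0/\varepsilon$, and $\mathbb E\nu(B)\ge(1-C\theta/\varepsilon)sf_0$. By (2.2),

$$\mathbb E\nu(B)\le f_0\big(s\,\mathbb E\operatorname{cap}(B)\big)^{1/2}.$$

So $s^{-1}\mathbb E\operatorname{cap}(B)\to1$. □

PROOF OF THEOREM 1.1. Put $\varepsilon'=\varepsilon/3$ and $t_\pm=(1\pm\varepsilon)t$. Both $\ell(t_\pm)$ are positive, because a given point is late at time $t_\pm$ with probability at most $h/t_\pm<1/2$.

For the first inequality in (1.2), take $s=1/\ell(t_+)$. We may assume $st\ge C_\varepsilon$, as otherwise there is nothing to prove. Then $q(s,t_+)\ge1/(2e)>1/10$. By Lemma 8.1(i) with $\varepsilon'$,

$$\delta>2(1-\varepsilon')st_+\ge2(1+\varepsilon')st.$$

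Corollary 1.3 gives $\mathbf P(\mathcal T\le t)\le e^{-\varepsilon st/6}$.

For the second, take $s=1/\ell(t_-)+C_\varepsilon/t$. Then $q(s,t_-)\le\frac12+\frac1{2e}<9/10$. By Lemma 8.1(ii),

$$\delta<2(1+\varepsilon')st_-\le2(1-\varepsilon')st.$$

Corollary 1.3 gives $\mathbf P(\mathcal T\le t)\ge e^{-st}$. □

**9. Persistence of Gaussian vectors.** We use the Brownian control method of Borell [6]. Nonnegativity of the covariances enters only through (9.2).

PROOF OF THEOREM 1.5. Write $Y_i=\langle v_i,Z\rangle$, with $Z$ a standard Gaussian vector in a Euclidean space. Let $\Pi$ be the projection onto the cone generated by the $v_i$, and let $K=\{x:\Pi x=0\}$ be the polar cone. Then $|\Pi x|=\operatorname{dist}(x,K)$ and $\delta=\mathbb E|\Pi Z|^2$. By symmetry, the probability in (1.6) is $\mathbf P(Z\in K)$. The first inequality is (3.1).

For $0\le t<1$ put $\tau=1-t$ and

$$v(t,x)=\tfrac12\,\mathbb E|\Pi(x+\sqrt{3\tau}Z)|^2,\qquad\mathcal U(t,x)=\frac4{3\tau}\,v(t,x).$$

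The function $v$ is smooth and satisfies $\partial_tv=-\frac32\Delta v$. Hence

$$\partial_t\mathcal U+\tfrac12\Delta\mathcal U-\tfrac12|\nabla\mathcal U|^2=\frac2{3\tau^2}\Big[2v-2\tau\Delta v-\tfrac43|\nabla v|^2\Big].\tag{9.1}$$

Fix $(t,x)$, and let $W_k$ be the squared $L^2$ norm of the degree $k$ part in the Hermite expansion of $\Phi(Z)=\Pi(x+\sqrt{3\tau}Z)$. The gradient of $\frac12|\Pi x|^2$ is $\Pi x$. The Jacobian $J$ of $\Pi$ is almost everywhere an orthogonal projection, so $\operatorname{tr}J=\operatorname{tr}J^2$. Therefore

$$2v=\sum_kW_k,\qquad|\nabla v|^2=W_0,\qquad3\tau\Delta v=\sum_kkW_k.$$

Any two vectors of the cone have nonnegative inner product, and so

$$\sum_k(-1)^kW_k=\mathbb E\langle\Phi(Z),\Phi(-Z)\rangle\ge0.\tag{9.2}$$

The bracket in (9.1) equals

$$-\tfrac13W_0+\tfrac13W_1-\tfrac13W_2+\sum_{k\ge3}\Big(1-\frac{2k}3\Big)W_k\le-\frac13\sum_k(-1)^kW_k\le0.$$

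By Itô's formula, $e^{-\mathcal U(t,B_t)}$ is a bounded submartingale, where $B$ is Brownian motion started at $0$. By convexity, $\mathcal U(t,x)\ge2|\Pi x|^2/(3\tau)$. So the submartingale tends to $0$ as $t\uparrow1$ on the event $B_1\notin K$, and it never exceeds $1$. Consequently

$$\mathbf P(Z\in K)\ge e^{-\mathcal U(0,0)}=e^{-2\delta}.\qquad\square$$

**10. Complements and unsolved problems.** (A) The bound (3.2) holds for all $s$, but our matching bound is sharp only when $\delta_A\gg1+sh$. For $t$ of order $h$ or smaller, crossing bottlenecks can be the main cost, and $\delta_V$ does not measure it. Let $\lambda_1,\dots,\lambda_{n-1}$ be the nonzero eigenvalues of $I-P$. We conjecture that, for all $s\le1$ and up to universal constants,

$$1+\max_o\Lambda_o(V)\asymp1+\delta_V(s)+\sum_j\log(1+s/\lambda_j).$$

(B) The proof of Theorem 1.2 suggests that a walk conditioned to cover early has local times close to $\frac12(\mathbb E\Pi_V\eta)^2$ in $L^1(\pi)$. We have not proved this.

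(C) Can the factor $u^{-3}$ be removed from (1.5)? A positive answer would make the complete graph the easiest graph to cover at all these time scales, up to a constant in the exponent.

(D) The statement of Theorem 1.1 makes sense for nonreversible transitive chains. Our proof uses reversibility both in the isomorphism theorem and in Section 6, and we do not know whether the theorem extends.
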